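\documentclass[12pt,a4paper]{amsart}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{a4wide,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Pic}{\mathrm{Pic}}

\title{Stein algebraic surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which smooth algebraic surfaces defined over $\Qb\subset\C$ are Stein manifolds. Such a surface is Stein precisely when it is affine, or when it contains no complete curve and its boundary supports a divisor of fibre type whose line bundle fails to be unitary flat on some infinitesimal neighbourhood. The criterion remains valid over $\C$, except possibly when the normal bundle of the boundary violates the Brjuno condition. As an application, we show that being Stein is not preserved by Galois conjugation, already for a rational surface over $\mathbb Q(\sqrt2)$.
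\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about recognizing Stein manifolds among algebraic surfaces. To do so, we describe the neighbourhoods of compact curves with semidefinite intersection matrix, allowing any configuration of components and any multiplicities.

Let $U$ be a smooth, connected, non-complete complex algebraic surface. Write $U=S\setminus B$, where $S$ is smooth and projective and $B$ has simple normal crossings. If $U$ is affine, it is Stein. Serre showed that the converse fails: the complement of a suitable section of a ruled surface over an elliptic curve is biholomorphic to $\C^*\times\C^*$, although its regular functions are constant. The following problem goes back to Hartshorne's discussion of this example \cite[Ch.~VI, \S3]{Ha}; see also \cite{Ne}.

\begin{problem}\label{prob}
Which smooth algebraic surfaces are Stein?
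\end{problem}

Classical results of Grauert and Goodman leave only one case undecided (Lemma \ref{classical}). In that case $B$ is connected and is the support of a divisor $D=\sum a_iB_i$, with $a_i>0$ and $D\cdot B_i=0$ for all $i$. We then say that $D$ is \emph{of fibre type}. Its \emph{type} $\tau(D)\in\{0,1,\dots,\infty\}$ is the supremum of the integers $k$ such that the restriction of $\cO_S(D)$ to the scheme $kD$ can be defined by locally constant transition functions of modulus one. The basic result is due to Ueda \cite{Ue1}, and extends work of Arnol'd \cite{Ar} on elliptic curves.

\begin{thm}[Ueda]\label{ueda}
Let $D$ be a smooth, connected, compact curve with $D^2=0$ in a complex surface.
\begin{enumerate}
\item[(i)] If $\tau(D)<\infty$, then $D$ has a basis of strongly pseudoconcave neighbourhoods.
\item[(ii)] If $\tau(D)=\infty$, and the normal bundle of $D$ is torsion or Diophantine, then $\cO(D)$ is unitary flat near $D$.
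\end{enumerate}
\end{thm}

Ueda later treated a rational curve with one node and non-unitary normal bundle \cite{Ue2}. Koike \cite{Ko} extended the theory to certain reduced nodal curves, among them trees and cycles, under additional hypotheses on the normal bundle and on the obstruction classes. These results do not decide Problem \ref{prob} for an arbitrary boundary. We solve the problem for all surfaces defined over number fields.

\begin{thm}\label{main}
Assume that $(S,B)$ is defined over $\Qb\subset\C$. The following are equivalent:
\begin{enumerate}
\item[(i)] $U$ is Stein;
\item[(ii)] either $U$ is affine, or $U$ contains no complete curve and $B$ is the support of a divisor $D$ of fibre type with $\tau(D)<\infty$;
\item[(iii)] $B$ is connected, $U$ contains no complete curve, and $U$ carries a non-constant holomorphic function.
\end{enumerate}
\end{thm}

The main step (Proposition \ref{finite}) is that part (i) of Theorem \ref{ueda} holds for \emph{every} divisor of fibre type. The difficulty is that the obstruction to flatness may vanish on some components of the boundary, or even on all of them, and be carried by the loops of the dual graph. We deal with this by solving Poisson equations in which each node acts as a long cylinder. We then extend part (ii) to every divisor of fibre type, under the Brjuno condition (Proposition \ref{infinite}). Over $\Qb$ this condition is automatic, by a theorem of Philippon and Waldschmidt (Proposition \ref{arith}).

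The implication (ii) $\Rightarrow$ (i) of Theorem \ref{main} thus holds for all complex surfaces, and the converse holds unless the normal bundle of $D$ is unitary and violates the Brjuno condition. We do not settle that remaining case.

Unitarity depends on the embedding of the ground field in $\C$, and so does the answer to Problem \ref{prob}. We show (Proposition \ref{galois}) that, for any totally real number field $K$ and any set of embeddings of $K$, there is a surface over $K$ which is Stein for exactly these embeddings. In particular, no property of the underlying abstract scheme characterizes Stein surfaces.

In Section \ref{sec2} we define the type and reduce its study to reduced nodal curves. Sections \ref{sec3} and \ref{sec4} deal with divisors of finite and of infinite type, respectively. Section \ref{sec5} contains the proof of Theorem \ref{main} and the application to conjugate surfaces.

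\subsection*{Notations and conventions}
A \emph{flat} line bundle is always unitary flat, and its sections are written in flat unitary frames. We abbreviate plurisubharmonic to psh, and normalize $dd^c$ so that $dd^c\log|x|=\delta_0$ on $\C$. For $(1,0)$-vectors $\xi,\xi'$ we put $\cL f(\xi,\xi')=\partial\bar\partial f(\xi,\bar\xi')$ and $\cL f(\xi)=\cL f(\xi,\xi)$. Neighbourhoods of compact curves are shrunk without mention, and are assumed to retract by deformation onto the curve. We write $A\lesssim A'$ if $A\leqslant CA'$ for a constant $C$, and $A\asymp A'$ if also $A'\lesssim A$.

\section{Boundaries of surfaces}\label{sec2}

\subsection{Divisors of fibre type}
A \emph{divisor of fibre type} on a smooth complex surface $W$ is a divisor $D=\sum a_iB_i$ such that its support $B$ is compact, connected and has simple normal crossings, the $a_i$ are positive with greatest common divisor $1$, and $D\cdot B_i=0$ for all $i$. The next lemma is well known.

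\begin{lemma}\label{classical}
Let $U=S\setminus B$ be as in the Introduction. Assume that $B$ is connected and that $U$ contains no complete curve. Then one of the following holds: $U$ is affine; all holomorphic functions on $U$ are constant; $B$ is the support of a divisor of fibre type.
\end{lemma}

\begin{proof}
If some combination of the $B_i$ has positive square, then $B$ supports an ample divisor and $U$ is affine \cite{Go}. If the intersection matrix is negative definite, then $B$ contracts to a normal point \cite{Gr}. Holomorphic functions on $U$ extend across that point, so they are constant. Otherwise the matrix is negative semidefinite and degenerate. Since $B$ is connected, its kernel is spanned by a vector with positive entries.
\end{proof}

\subsection{The type}
Let $D$ be of fibre type. A \emph{flat system of order $k\geqslant1$} is a family of local equations $s_\alpha$ of $D$, on open sets covering $B$, such that
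$$
s_\alpha/s_\beta\equiv t_{\alpha\beta}\pmod{s_\beta^k},\qquad t_{\alpha\beta}\text{ locally constant},\quad|t_{\alpha\beta}|=1 .
$$
Thus $\tau(D)$ is the supremum of the orders of flat systems, and is $0$ if there are none. A system is \emph{exact} if $s_\alpha=t_{\alpha\beta}s_\beta$.

By the maximum principle, a holomorphic section of a flat bundle on $B$ is flat. Hence, if $\tau(D)\geqslant1$, the cocycle $(t_{\alpha\beta})$ defines a character $\chi:\pi_1(B)\to\mathrm U(1)$ which does not depend on the system. We denote by $E$ the corresponding flat bundle on $W$, and regard the $s_\alpha$ as local sections of $E$.

Fix generators $\gamma_i$ of $\pi_1(B)$. For any character $\chi$, put $\|\chi\|=\min(1,\max_i|\chi(\gamma_i)-1|)$. We say that $\chi$ satisfies the \emph{Brjuno condition} if it has finite order, or if
\begin{equation}\label{brjuno}
\sum_{k\geqslant0}2^{-k}\log(1/\omega_k)<\infty,\qquad\text{where }\ \omega_k=\min_{1\leqslant n\leqslant2^k}\|\chi^n\| .
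\end{equation}

\subsection{Reduction to reduced divisors}

\begin{lemma}\label{reduction}
Let $D\subset W$ be of fibre type. There is a proper map $\pi:W'\to W$ from a smooth surface, finite and \'etale over $W\setminus B$, such that the reduced curve $D'=\pi^{-1}(B)$ is of fibre type and:
\begin{enumerate}
\item[(i)] $\tau(D)=\infty$ if and only if $\tau(D')=\infty$;
\item[(ii)] if $D'$ has an exact flat system, so does $D$;
\item[(iii)] if $\tau(D)=\infty$ and the character of $D$ satisfies the Brjuno condition, so does the character of $D'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the least common multiple of the $a_i$. The bundle $\cO_W(D)$ is topologically trivial, so it comes from $H^1(W,\cO)$ and has an $N$-th root. Extract an $N$-th root $t$ of its canonical section $s$, and normalize. Over a node the equation is $t^N=x^ay^b$, with $a$ and $b$ dividing $N$. As in semistable reduction, the normalization has only $A_l$ singularities, and on its minimal resolution $W'$ the divisor $D'$ of $t$ is reduced with simple normal crossings. It is connected because the $a_i$ are coprime. Since $ND'=\pi^*D$, it is of fibre type.

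Taking $N$-th roots of a flat system of order $k$ for $D$ gives one of order $Nk$ for $D'$. Conversely, let $(s'_\alpha)$ be a flat system of order $Nk$ for $D'$. Let $O$ be a small polydisc centred on $B$, and $O'$ a component of $\pi^{-1}(O)$. As $D'\cap O'$ is simply connected, suitable branches of the functions $\log(s'_\alpha/t)$, changed by imaginary constants, glue to a section of $\cO_{O'}/(t^{Nk})$. This section lifts to a holomorphic function $g$ on $O'$, because $H^1(O',\cO)=0$ by rationality of $A_l$ singularities.

Put $s_O=s\exp(\operatorname{tr}g)$, the trace being taken over all $N$ sheets. Then $\log|s_O|$ is the sum of the $\log|s'_\alpha|$ over the sheets, up to $O(|s|^k)$. So $\log|s_{O_1}/s_{O_2}|=O(|s|^k)$ on overlaps. A holomorphic function whose real part is $O(|s|^k)$ is locally congruent to an imaginary constant modulo $s^k$. Hence $(s_O)$ is a flat system of order $k$. This proves (i), and the same construction proves (ii).

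For (iii), the two characters satisfy $\chi'^N=\pi^*\chi$. The group $\pi_1(W\setminus B)$ surjects onto $\pi_1(W)$ and contains $\pi_1(W'\setminus D')$ with finite index. So the image of $H_1(D',\mathbb Z)$ contains $eH_1(B,\mathbb Z)$ for some $e\geqslant1$. Therefore $\|\chi^{en}\|\lesssim\|\chi'^n\|$, and $\chi'$ has finite order if $\chi$ has.
\end{proof}

\section{Divisors of finite type}\label{sec3}

This section is devoted to the following result.

\begin{Prop}\label{finite}
Let $D\subset W$ be of fibre type, with support $B$ and $\tau(D)<\infty$. Then there is a smooth, strictly psh function on $W\setminus B$ which tends to $+\infty$ along $B$.
\end{Prop}

Such a function on the cover of Lemma \ref{reduction} can be summed over the sheets. \emph{We therefore assume in this section that $D$ is reduced.} We denote its components by $D_i$. At each node we use a chart $|x|,|y|<3$ in which $D=\{xy=0\}$. Derivatives on $W\setminus D$ are measured in the metric $|dx/x|^2+|dy/y|^2$ in these charts. Elsewhere we use $|dz|^2+|ds/s|^2$, in finitely many charts $(z,s)$ with $D=\{s=0\}$. We fix smooth retractions $r$ of neighbourhoods of the $D_i$ onto $D_i$, given by the coordinate projections in the node charts.

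\subsection{Type zero}
Assume that $\tau(D)=0$. The bundle $\cO(D)|_{D_i}$ has degree zero, so it has a flat Hermitian metric. Extend this metric to a neighbourhood of $D_i$, and put $\rho_i=-\log\|s\|_i$. Choose the node coordinates and the extensions so that, in the chart at a node $p\in D_i$,
$$
\rho_i=X+Y+c_{i,p},\qquad X=-\log|x|,\quad Y=-\log|y|,
$$
with $c_{i,p}$ constant. This is achieved by multiplying $x$ by a unit in $x$ and $y$ by a unit in $y$. Then $dd^c\rho_i$ is $O(e^{-\rho_i})$, and vanishes in the node charts.

For $p\in D_i\cap D_j$, put $d_{i,p}=c_{j,p}-c_{i,p}$. This is a real $1$-cochain on the dual graph. It is not a coboundary, since otherwise the metrics could be rescaled to agree at the nodes, giving $\tau(D)\geqslant1$. After rescaling the metrics, we may assume that it is harmonic. Thus $\sum_pd_{i,p}=0$ for each $i$, and the numbers $d_p^2:=d_{i,p}^2$ are not all zero.

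Consequently there is a harmonic function $v_i$ on $D_i$ minus its nodes, of the form $2d_{i,p}X+\gamma_{i,p}+O(|x|)$ near each node $p$; here $D_i$ is the $x$-axis. The difference
$$
e_{i,p}=(\rho_j^2+2d_{j,p}Y+\gamma_{j,p})-(\rho_i^2+2d_{i,p}X+\gamma_{i,p})
$$
is a constant. Let $\eta>0$ be $2\sum_pd_p^2$ divided by the total number of vertices and edges of the dual graph. There are constants $k_i$ and quadratic polynomials $f_{i,p}$ such that
\begin{equation}\label{graph}
f_{i,p}(0)=k_i,\quad f_{i,p}(t)=f_{j,p}(1-t)+e_{i,p},\quad f_{i,p}''=\eta-2d_p^2,\quad\sum_pf_{i,p}'(0)=\eta .
\end{equation}
Indeed, the first three conditions determine the $f_{i,p}$ from the $k_i$. The last one is then a Poisson equation for $(k_i)$ on the connected dual graph, and its right-hand side has sum zero by the choice of $\eta$.

By the last condition in \eqref{graph}, there is a function $u_i$ on $D_i$ minus its nodes such that $u_i-f_{i,p}'(0)X$ is smooth at each $p$, and $dd^cu_i$ extends to a smooth, strictly positive form on $D_i$. Pull back $u_i$ and $v_i$ by $r$, and set
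$$
h_i=\rho_i^2+v_i+k_i+\frac{u_i}{\rho_i}+\sum_p\frac{f_{i,p}''}{2}\,\vartheta(|x|)\frac{X^2}{\rho_i^2},
$$
where $\vartheta$ is a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Write $\rho=\rho_i$. In the region $1/3\leqslant X/(X+Y)\leqslant2/3$ of a node chart, \eqref{graph} shows that the derivatives of order $k$ of $h_i-h_j$ are $O(\rho^{-1-k})$. Glue $h_i$ and $h_j$ there by a cut-off function of $X/(X+Y)$. We obtain a function $h$ on $W\setminus D$ with $h\sim\rho^2$ and $dh\neq0$. The gluing changes the Levi form by $O(\rho^{-3})$.

We compute $\cL h$ on $\ker\partial h$. Away from the nodes it is $\gtrsim1/\rho$, because of the term $u_i/\rho_i$. Now let $|x|\leqslant1$ and $X/(X+Y)\leqslant2/3$, and let $\xi\in\ker\partial h$ satisfy $\xi(x)=x$. Then
$$
\xi(\rho)=\frac{d_{i,p}+O(|x|+\rho^{-1})}{2\rho},
$$
and so, for some $c>0$,
$$
\cL h(\xi)\geqslant\frac{2d_p^2+f_{i,p}''}{4\rho^2}+\frac{c|x|^2}{\rho}-O\!\left(\frac{|x|}{\rho^2}+\frac1{\rho^3}\right)\geqslant\frac{\eta}{4\rho^2}-O(\rho^{-3}).
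$$
The level sets of $h$ near $D$ are therefore compact and strictly pseudoconvex. A sufficiently convex increasing function of $h$ proves Proposition \ref{finite} in this case.

\subsection{A Poisson equation on nodal curves}
Let $M$ be a flat bundle on $D$. We consider families $v_\ell$, defined for large real $\ell$, of smooth sections of $M$ on $D$ minus its nodes. Such a family is \emph{admissible} if it is a finite combination of fixed sections with coefficients rational in $\ell$, and if on the two branches at each node it has the form
\begin{equation}\label{adm}
v_\ell=c+\kappa\log|x|+h_1(x),\qquad v_\ell=c'-\kappa\log|y|+h_2(y),\qquad c'=c-\kappa\ell .
\end{equation}
Here $h_1$ and $h_2$ are smooth and vanish at $0$, and $c,c',\kappa,h_1,h_2$ depend on $\ell$. The last equation says that the logarithmic terms agree on the cylinder $|xy|=e^{-\ell}$.

\begin{lemma}\label{poisson}
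Let $\varphi$ be an $M$-valued $2$-form on $D$, smooth on each component. If $M$ is trivial, assume that $\int_D\varphi=0$. Then there is an admissible family with $dd^cv_\ell=\varphi$ away from the nodes.
\end{lemma}

\begin{proof}
Let $q$ be the number of components on which $M$ is trivial. Given the coefficients $\kappa$ at the nodes, we must solve a Poisson equation on each component, with Dirac masses $\pm\kappa$. This imposes $q$ conditions on the total masses, and leaves $q$ free constants. Together with the equations $c'=c-\kappa\ell$, we get a square linear system for these constants and the $\kappa$. Its coefficients are affine in $\ell$.

Let $v$ solve the homogeneous system for some $\ell>0$. Apply Green's formula on the complement $D^\circ$ of the discs of radius $e^{-\ell/2}$ around the nodes. On the two circles at a node, $v$ has equal mean values and opposite fluxes, so these contributions cancel. What remains is
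$$
\int_{D^\circ}|dv|^2+\sum\int_{\text{discs}}\bigl(|dh_1|^2+|dh_2|^2\bigr)=0 .
$$
Hence $v$ is a flat section of $M$ on $D$. If $M$ is non-trivial, the system is therefore invertible over $\C(\ell)$. If $M$ is trivial, it has corank one. The sum of the $q$ mass conditions then gives its only compatibility condition, which is $\int_D\varphi=0$.
\end{proof}

\subsection{Positive type}
Assume now that $\tau(D)=m\geqslant1$. Fix a flat system $(s_\alpha)$ of order $m$. After multiplying it by a constant and changing the node coordinates, we may assume that it includes the equations $xy$ on the node charts. We call the sets $|x|,|y|<1$ the \emph{necks}, and their complement the \emph{thick part}.

The differences of the sections $s_\alpha^{-m}$ of $E^{-m}$ are holomorphic across $D$. By a partition of unity we obtain a smooth section $\sigma$ of $E$, with $\sigma/s_\alpha=1$ on $D$, such that
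$$
\sigma^{-m}=s_\alpha^{-m}+g_\alpha .
$$
Here $g_\alpha$ is smooth across $D$, and we arrange that $\sigma=xy$ on the necks. Write $\sigma=e^{-\ell+i\theta}$. The function $\ell$ is globally defined, and the local level sets of $\sigma$ foliate $W\setminus D$ by real surfaces. For a section $w$ of a flat bundle, let $Pw$ be the restriction of $dd^cw$ to the leaves.

An admissible family $v_\ell$ defines a section $\hat v$ on $W\setminus D$, in which the parameter is replaced by the function $\ell$. Outside the node charts, put $\hat v=v_\ell\circ r$. Inside them, put
$$
\hat v=c+\kappa\log|x|+\vartheta(|y|)h_1(x)+\vartheta(|x|)h_2(y).
$$
If $v_\ell$ is harmonic for $|x|,|y|<1$, then $P\hat v=0$ on the necks.

\subsubsection{An almost harmonic section}
Below, $\widetilde O(e^{-j\ell})$ means $O(\ell^Ae^{-j\ell})$ for some $A$.

\begin{lemma}\label{w}
There are finitely many admissible families $v$ and $v_{j,n}$, of sections of $E^{-m}$ and $E^{-m-n}$ respectively, such that
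$$
w=\sigma^{-m}+\hat v+\sum_{j=1}^{m+1}\sum_ne^{-j\ell+in\theta}\,\hat v_{j,n}
$$
satisfies $Pw=0$ on the necks and $Pw=\widetilde O(e^{-(m+2)\ell})$ on the thick part. Moreover:
\begin{enumerate}
\item[(i)] $v_\ell=v^0+v^1/\ell+\cdots$, and its logarithmic coefficients are $\kappa=\kappa^1/\ell+O(\ell^{-2})$;
\item[(ii)] either the antiholomorphic form $\beta=\bar\partial(g_\alpha|_D+v^0)$ on $D$ is non-zero, or $\kappa^1\neq0$ at some node.
\end{enumerate}
\end{lemma}

\begin{proof}
Near the thick part, use $(r,\sigma)$ as smooth coordinates. Express $dz$ and $ds_\alpha/s_\alpha$ in terms of $dr$, $d\sigma/\sigma$ and their conjugates. The coefficients are smooth in $(r,\sigma)$, and at $\sigma=0$ they are those of the product complex structure. Taylor's formula therefore gives asymptotic expansions
$$
P(\sigma^{-m})=dd^c(g_\alpha|_D)+\cdots,\qquad P(e^{-j\ell+in\theta}\hat v)=e^{-j\ell+in\theta}(dd^cv_\ell+\cdots).
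$$
The dots stand for terms $e^{-k\ell+in'\theta}\varphi$, with $k\geqslant1$ and $|n'|\leqslant k$, where $\varphi$ is a form on $D$ depending rationally on $\ell$.

We remove the terms of $Pw$ in increasing order of $j=0,\dots,m+1$. Suppose that $Pw$ vanishes on the necks, and that its expansion begins with $\sum_ne^{-j\ell+in\theta}\varphi_n$. The $\varphi_n$ then vanish for $|x|,|y|<1$. If $E^{-m-n}$ is trivial, then $e^{-in\theta}d\theta\wedge dd^cw$ is an exact scalar $3$-form. Its integral over a level set of $\ell$ is thus zero, which gives $\int_D\varphi_n=\widetilde O(e^{-\ell})$. Being rational in $\ell$, this integral vanishes. So Lemma \ref{poisson} provides $v_{j,n}$ with $dd^cv_{j,n}=-\varphi_n$, and adding the corresponding terms completes the step. For $j=0$ only $n=0$ occurs, and $dd^cv_\ell=-dd^c(g_\alpha|_D)$.

To prove (i), let $\ell^\nu u$ be the leading term of $v_\ell$. By \eqref{adm}, $u$ has no logarithmic terms, and its jumps at the nodes are $-\kappa_*$, where $\kappa_*$ is the coefficient of $\ell^{\nu-1}$ in $\kappa$. Suppose that $\nu>0$. Then $u$ is harmonic, hence flat, on each component. Pair $\bar u$ with the Poisson equation satisfied by the coefficient of $\ell^{\nu-1}$. The form $dd^c(g_\alpha|_D)$ does not contribute: it is exact on each component, because $\bar\partial g_\alpha$ does not depend on $\alpha$. We get $\sum|\kappa_*|^2=0$. So $u$ is a flat section on $D$, and $\ell^\nu u$ can be subtracted from $v_\ell$. Repeating this proves (i). The jumps of $v^0$ are $-\kappa^1$.

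Finally, suppose that $\beta=0$ and that all the $\kappa^1$ vanish. Then $g_\alpha|_D+v^0$ is holomorphic on $D$, nodes included, and extends locally to a holomorphic section $G_\alpha$. The differences of the sections $s_\alpha^{-m}+G_\alpha$ vanish on $D$. Their $(-m)$-th roots form a flat system of order $m+1$, contrary to $\tau(D)=m$.
\end{proof}

\subsubsection{The Levi form}
On the thick part, put $e_1=\partial_z$, $e_2=s_\alpha\partial_{s_\alpha}$, $\lambda=1$ and $\kappa=0$. On a neck, put
$$
e_1=x\partial_x-y\partial_y,\qquad e_2=x\partial_x,\qquad\lambda=|x|^2+|y|^2\geqslant2e^{-\ell},
$$
and let $\kappa$ be the logarithmic coefficient of $v$. Put $\mu=|\kappa|+\lambda^{1/2}$, and write $w=s_\alpha^{-m}+a$. The first and second derivatives of $a$ are bounded, and $|w|\asymp|e_2w|\asymp e^{m\ell}$. We claim that
\begin{equation}\label{est}
|e_1a|+|\bar e_1a|\lesssim\mu,\qquad|\cL a(e_1,e_2)|+|\cL a(e_2,e_1)|\lesssim Q:=\frac{|\kappa|}{\ell}+\frac{\lambda^{1/2}}{\ell^2}.
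\end{equation}
The terms of $w$ with $j\geqslant1$ contribute $\widetilde O(e^{-\ell})=o(\lambda^{1/2}\ell^{-2})$. Up to errors of that size, the mixed derivatives come only from the dependence of $v_\ell$ on $\ell$. Now $\partial_\ell v_\ell=O(\ell^{-2})$ by Lemma \ref{w}(i), and $|\partial_\ell\kappa|\lesssim|\kappa|/\ell$ because $\kappa$ is rational. This proves \eqref{est}.

\begin{lemma}\label{levi}
For each $\varepsilon>0$ there is a constant $C_\varepsilon$ with the following property. If $\psi$ is a real admissible family, then $h=|w|^2+\hat\psi$ is strictly psh at all points, close enough to $D$, at which
\begin{equation}\label{criterion}
|\bar e_1w|^2+\cL\hat\psi(e_1)>\varepsilon|\kappa|^2+C_\varepsilon\lambda/\ell^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $e=e_1+O(\mu e^{-m\ell})e_2$ be the vector such that $e(w)=0$. The real plane defined by $e$ differs from the tangent plane of the leaf by $O(\mu e^{-m\ell})$, in the direction of $e_2$. Since $\cL w=\cL a$, we get from \eqref{est}
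$$
|\cL w(e)|\lesssim|Pw|+\mu e^{-m\ell}Q+\mu^2e^{-2m\ell}.
$$
The second derivatives of $\hat\psi$ are $\widetilde O(1)$. Using the identity
$$
\cL|w|^2(\xi)=|\xi w|^2+|\bar\xi w|^2+2\operatorname{Re}\bigl(\bar w\,\cL w(\xi)\bigr)
$$
and its polarization, we obtain
\begin{gather*}
\cL h(e_2)\asymp e^{2m\ell},\qquad|\cL h(e,e_2)|\lesssim e^{m\ell}Q+\widetilde O(1),\\
\cL h(e)\geqslant|\bar e_1w|^2+\cL\hat\psi(e_1)-C\mu Q-\mu\,\widetilde O(e^{-\ell}).
\end{gather*}
Only the $\widetilde O$ terms depend on $\psi$. We have $Q\leqslant\mu$ and $\widetilde O(e^{-\ell})=o(Q)$. Hence, for large $\ell$,
$$
\cL h(e)-\frac{|\cL h(e,e_2)|^2}{\cL h(e_2)}\geqslant|\bar e_1w|^2+\cL\hat\psi(e_1)-C'\mu Q,
$$
with $C'$ independent of $\psi$. It remains to note that $C'\mu Q\leqslant\varepsilon|\kappa|^2+C_\varepsilon\lambda/\ell^2$ for large $\ell$.
\end{proof}

\subsubsection{End of the proof of Proposition \ref{finite}}
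Fix a $2$-form $\varphi_+$ on $D$ which is smooth and strictly positive on each component. Given a smooth form $\varphi_-\geqslant0$ with the same total mass, Lemma \ref{poisson} gives a real admissible family $\psi_0$ with $dd^c\psi_0=\varphi_+-\varphi_-$. On a neck,
$$
\cL\hat\psi_0(e_1)=|x|^2\partial_x\partial_{\bar x}h_1+|y|^2\partial_y\partial_{\bar y}h_2 .
$$
On the thick part, $\cL\hat\psi_0(e_1)$ is computed on $D$, up to $\widetilde O(e^{-\ell})$. So $\varphi_+$ contributes at least $c\lambda$ everywhere, for a constant $c>0$ independent of $\varphi_-$. We place $\varphi_-$ where $|\bar e_1w|^2$ can absorb it. On the necks we use
\begin{equation}\label{dbar}
\bar e_1w=\kappa/2+\bar x\,\partial_{\bar x}h_1-\bar y\,\partial_{\bar y}h_2+\widetilde O(e^{-\ell}),
\end{equation}
where $h_1$ and $h_2$ now refer to $v$.

\emph{Case $\beta\neq0$.} Choose a closed disc in the interior of the thick part of $D$ on which $\beta$ has no zeros, and let $\varphi_-$ be supported in it. Over this disc, $|\bar e_1w|^2$ is bounded below by a positive constant. Take $\psi=\delta\psi_0$, with $\delta>0$ so small that \eqref{criterion} holds there for large $\ell$. It then holds on the whole thick part. On the necks, \eqref{dbar} gives
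$$
|\bar e_1w|^2\geqslant\delta'\bigl(|\kappa|^2/8-C\lambda\bigr)\qquad\text{for any }0<\delta'\leqslant1 .
$$
Choosing $\delta'$ with $C\delta'<c\delta/2$, and $\varepsilon=\delta'/8$, we get \eqref{criterion} on the necks as well.

\emph{Case $\beta=0$.} Now $\partial_{\bar x}h_1$ and $\partial_{\bar y}h_2$ are $O(1/\ell)$, so that
$$
|\bar e_1w|^2\geqslant|\kappa|^2/8-C\lambda/\ell^2 .
$$
Take $\varepsilon=1/16$ and $\psi=K\psi_0/\ell^2$, where $cK>C+C_\varepsilon$. By Lemma \ref{w}(ii), there is a node with $\kappa^1\neq0$. Spread $\varphi_-$ over an annulus $e^{-2T}<|x|<e^{-T}$ at that node, with density $O(1/T)$ with respect to $|dx/x|^2$. Its contribution to \eqref{criterion} is $O(K/(T\ell^2))$, and is confined to that neck. For $T$ large, this is smaller than $|\kappa|^2/16$. So \eqref{criterion} holds everywhere near $D$.

In both cases $h$ is strictly psh near $D$, and $h\sim e^{2m\ell}$. This proves Proposition \ref{finite}.\qed

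\section{Divisors of infinite type}\label{sec4}

\subsection{Convergence}
The proof of the next result adapts Ueda's functional equation \cite{Ue1}, which was used at nodes by Koike \cite{Ko}. It relies on the majorant method of Siegel \cite{Si} and Brjuno \cite{Br}. For conditions of Brjuno type in the case of smooth submanifolds, see \cite{GS}.

\begin{Prop}\label{infinite}
Let $D$ be of fibre type with $\tau(D)=\infty$, and assume that its character $\chi$ satisfies the Brjuno condition. Then $D$ has an exact flat system.
\end{Prop}

\begin{proof}
By Lemma \ref{reduction}, we may assume that $D$ is reduced.

\emph{Step 1: a formal solution.} Let $n\geqslant2$, and let $u$ be a section of $E$ over $nD$ which generates the ideal of $D$. We claim that $u$ lifts to $(n+1)D$. By hypothesis there is a section $u'$ over $(n+1)D$ generating that ideal. Comparing orders of vanishing, we can write $u=\sum_{0<j<n}c_ju'^j$ with $c_j\in H^0(D,E^{1-j})$. The $c_j$ are flat, so they extend to $W$, and the same sum defines a lift.

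Let $\Pi$ be the set of nodes of $D$, or a single point if $D$ is smooth. The curve $D_0=D\setminus\Pi$ is Stein. By \cite{Siu}, it has a Stein neighbourhood with a holomorphic retraction $z$ onto $D_0$. Fix a generating section of $E$ over $2D$. Lift it to $s_0$ on this neighbourhood, and to $s_p$ near each $p\in\Pi$. After scaling, we have disjoint charts $|x|,|y|<3$ in which $s_p=xy$, or $s_p=y$ if $D$ is smooth.

A \emph{cochain} $F=(F_0,(F_p))$ consists of holomorphic sections of a flat bundle on $D_0$ and on the parts of $D$ inside the charts. We extend $F_0$ by means of $z$. We extend $F_p$ as $F_p(x,0)+F_p(0,y)-F_p(0,0)$, or as $F_p(x,0)$ in the smooth case. Let $\|F\|$ be the largest of the suprema of $|F_0|$ outside the discs of radius $1/2$, and of $|F_p|$ on the discs of radius $2$. Let $\|\delta F\|$ be the supremum of the $|F_0-F_p|$ on the annuli between these radii.

We look for cochains $F_n$ with values in $E^{1-n}$ such that the solutions $u_\alpha$ of
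\begin{equation}\label{functional}
s_\alpha=u_\alpha+\sum_{n\geqslant2}F_{\alpha,n}u_\alpha^n,\qquad\alpha\in\{0\}\cup\Pi,
\end{equation}
agree on the overlaps. Suppose that $F_2,\dots,F_{n-1}$ make them agree modulo $s^n$. By the claim above, $F_n$ can be chosen so that they agree modulo $s^{n+1}$. When $E^{1-n}$ is trivial, we normalize $F_n$ to vanish at a fixed point of $\Pi$.

\emph{Step 2: the linear estimate.} Put $\epsilon_n=\|\chi^n\|$ if $\chi^n\neq1$, and $\epsilon_n=1$ otherwise. Then
\begin{equation}\label{linear}
\|F_n\|\leqslant C\epsilon_{n-1}^{-1}\|\delta F_n\|,
\end{equation}
with $C$ independent of $n$. To see this, glue $F_{0,n}$ and the $F_{p,n}$ by fixed cut-off functions on the annuli. We obtain a continuous section $f$ on $D$, smooth on each component, with $\|\bar\partial f\|_{C^1}\lesssim\|\delta F_n\|$. The bundle is flat, so $\partial f$ and $\bar\partial f$ have the same $L^2$ norm on each component. Interior estimates for $\bar\partial$, applied to $\partial f$, give $\sup|df|\lesssim\|\delta F_n\|$, uniformly in $n$. Integrating along the loops $\gamma_i$, or from the point of normalization, yields \eqref{linear}.

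\emph{Step 3: the majorant.} Put $A(u)=\sum\|F_n\|u^n$, and write $u$ also for the common formal solution of \eqref{functional}. On an overlap,
\begin{equation}\label{difference}
s_0-s_p=\sum_n(F_{0,n}-F_{p,n})u^n .
\end{equation}
Let $b$ be a boundary point of one of the annuli, say on the $x$-axis. If $|x(b)|=1/2$, restrict \eqref{difference} to the curve $z=b$, with parameter $\zeta=s_0$. If $|x(b)|=2$, restrict it to the curve $x=x(b)$, with parameter $\zeta=s_p$. In both cases $F_{0,n}$ and $F_{p,n}$ are holomorphic in $\zeta$ and bounded by $3\|F_n\|$, on a disc $|\zeta|\leqslant r_0$ independent of $n$ and $b$. Moreover, $s_0-s_p=O(\zeta^2)$.

By \eqref{functional} and Cauchy's estimates, the series $\zeta(u)$ is majorized by the solution $Z(u,A)$ of
$$
Z=u+\frac{3A}{1-Z/r_0},\qquad Z(0,0)=0 .
$$
By \eqref{difference}, the series $\sum(F_{0,n}-F_{p,n})(b)\,u^n$ is then majorized by a constant multiple of $(Z^2+AZ)/(1-Z/r_0)$. The maximum principle and \eqref{linear} now give
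$$
\|F_n\|\leqslant\epsilon_{n-1}^{-1}\,[u^n]\,\Phi(u,A(u)).
$$
Here $[u^n]$ denotes the coefficient of $u^n$, and $\Phi$ is a convergent series with non-negative coefficients and no terms of degree less than $2$.

Let $\sum b_nu^n$ be the convergent solution, vanishing at $0$, of $b=\Phi(u,b)$. By induction $\|F_n\|\leqslant\Delta_nb_n$, where $\Delta_1=1$ and
$$
\Delta_n=\epsilon_{n-1}^{-1}\max\{\Delta_{n_1}\cdots\Delta_{n_j}:\ j\geqslant2,\ n_1+\dots+n_j=n\}.
$$

\emph{Step 4: Brjuno's count.} It remains to show that $\log\Delta_n=O(n)$. The number $\Delta_n$ is a product of factors $\epsilon_{l-1}^{-1}$ over the inner vertices of a rooted tree with $n$ leaves, where $l$ is the number of leaves below the vertex. There are fewer than $n$ factors. This suffices when $\chi$ has finite order.

Otherwise, fix $k$, and call a vertex \emph{small} if $\epsilon_{l-1}<\omega_k/2$. A small vertex has $l>2^k$. By the triangle inequality, the values of $l$ at two nested small vertices differ by more than $2^k$. So at most $n/2^k$ small vertices have fewer than two maximal small descendants, and there are at most $2n/2^k$ small vertices in all. Hence
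$$
\log\Delta_n\leqslant n\log(2/\omega_0)+2n\sum_{k\geqslant0}2^{-k}\log(2/\omega_{k+1})=O(n)
$$
by \eqref{brjuno}. Thus the series in \eqref{functional} converge, and the $u_\alpha$ form an exact flat system.
\end{proof}

\subsection{Divisors defined over number fields}
Transcendence estimates are a known way to control small divisors with algebraic multipliers; see for instance \cite{Mc}. We need the following consequence of the main theorem of \cite{PW}.

\begin{thm}[Philippon--Waldschmidt]\label{pw}
Let $G$ be a commutative algebraic group over $\Qb$, with a fixed $\Qb$-basis of its Lie algebra. Let $v\in\operatorname{Lie}G(\C)$ be such that $\exp v\in G(\Qb)$. There are constants $c,A>0$ with the following property. If $\Lambda$ is a linear form with integer coefficients of absolute value at most $H$, where $H\geqslant3$, and if $\Lambda(v)\neq0$, then
$$
|\Lambda(v)|\geqslant\exp\bigl(-c(\log H)^A\bigr).
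$$
\end{thm}

\begin{Prop}\label{arith}
Let $D$ be a divisor of fibre type on a smooth projective surface, both defined over $\Qb$. If $\tau(D)\geqslant1$, then the character of $D$ satisfies the Brjuno condition.
\end{Prop}

\begin{proof}
We may assume that $\chi$ has infinite order. The group $J=\Pic^0(B)$ is a semiabelian variety over $\Qb$, and
$$
J(\C)=H^1(B,\cO)/H^1(B,2\pi i\mathbb Z).
$$
The characters of $\pi_1(B)$ form the compact subgroup $H^1(B,i\mathbb R)/H^1(B,2\pi i\mathbb Z)$. The point corresponding to $\chi$ is $\cO(D)|_B$, which lies in $J(\Qb)$. Let $u\in H^1(B,i\mathbb R)$ be a logarithm of this point, and let $\varpi_1,\dots,\varpi_g$ be a basis of the period lattice.

For $n\geqslant1$ there are integers $m_i=O(n)$ with
$$
\|\chi^n\|\asymp\Bigl|nu-\sum m_i\varpi_i\Bigr|\neq0 .
$$
Some coordinate of this vector is non-zero. It is the value of an integral linear form, with coefficients $O(n)$, at the fixed point $(u,\varpi_1,\dots,\varpi_g)$ of $\operatorname{Lie}J^{g+1}(\C)$. Theorem \ref{pw} gives $\log(1/\omega_k)=O(k^A)$ for $k\geqslant1$, and \eqref{brjuno} follows.
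\end{proof}

\section{Stein surfaces}\label{sec5}

\subsection{The criterion}
We first combine the results of the last two sections.

\begin{Prop}\label{dichotomy}
Let $D$ be a divisor of fibre type, with support $B$, on a smooth complex projective surface $S$, and let $U=S\setminus B$.
\begin{enumerate}
\item[(i)] If $\tau(D)<\infty$, then $U$ is strongly pseudoconvex. It is Stein if and only if it contains no complete curve.
\item[(ii)] Assume that $\tau(D)=\infty$ and that $\chi$ satisfies the Brjuno condition, as it does when $(S,D)$ is defined over $\Qb$. If $\chi$ has finite order, then $U$ contains complete curves. If $\chi$ has infinite order, then every holomorphic function on $U$ is constant.
\end{enumerate}
\end{Prop}

\begin{proof}
In case (i), Proposition \ref{finite} gives an exhaustion of $U$ which is strictly psh outside a compact set. By Grauert's theorem \cite{Gr}, $U$ is a proper modification of a Stein space at finitely many points, and the assertion follows.

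In case (ii), Propositions \ref{infinite} and \ref{arith} give a holomorphic section $u$ of $E$ near $B$, with divisor $D$. If $\chi$ has order $q$, then $u^q$ is a function, and its small non-zero levels are compact curves in $U$.

Suppose that $\chi$ has infinite order. Passing to the cover of Lemma \ref{reduction}, we may work near a reduced divisor. For small $r>0$, the hypersurface $\Sigma=\{|u|=r\}$ is compact, and is foliated by the complex curves on which $u$ is locally constant. Paths in the divisor lift to the leaves, also across the nodes. So every leaf meets a given transversal circle in an orbit of the image of the character, and is therefore dense in $\Sigma$. A holomorphic function attains its maximum modulus on $\Sigma$, and is constant on a leaf where it does so. It is then constant on $\Sigma$, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
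A connected Stein surface has one end and contains no compact curve, so (i) implies (iii).

Assume (iii), and suppose that $U$ is not affine. By Lemma \ref{classical}, $B$ is the support of a divisor $D$ of fibre type. Proposition \ref{dichotomy}(ii) excludes $\tau(D)=\infty$, so (ii) holds.

Finally, (ii) implies (i) by Proposition \ref{dichotomy}(i).
\end{proof}

\subsection{Conjugate surfaces}
In our last result the boundary comes from a rational curve with one node. For this particular boundary, the analytic input is already available in \cite{Ue2,Ko}.

\begin{Prop}\label{galois}
Let $K$ be a totally real number field, and let $\mathcal S$ be any set of embeddings $K\to\mathbb R$. There is a smooth, quasi-projective, rational surface $U$ over $K$ such that $U_\iota(\C)$ is Stein for $\iota\in\mathcal S$, and has only constant holomorphic functions for $\iota\notin\mathcal S$.
\end{Prop}

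\begin{proof}
Choose a non-zero algebraic integer $a\in K$ such that $\iota(a)>0$ exactly when $\iota\in\mathcal S$. Consider the nodal cubic $y^2=x^2(x+a)$. Its smooth points are the flex at infinity and the points
$$
p(t)=(t^2-a,\ t^3-at),\qquad t^2\neq a .
$$
The function $\lambda(t)=(t-\sqrt a)/(t+\sqrt a)$ identifies the group of smooth points with $\mathbb G_m$.

Choose integers $t_1,\dots,t_9$ successively, with $t_i^2\neq a$, as follows. We require $t_i-\sqrt a$ to be divisible by a prime of $K(\sqrt a)$ which divides neither $2a$ nor any $t_j\pm\sqrt a$ with $j<i$. This is possible because there are infinitely many primes of degree one. The numbers $\lambda_i=\lambda(t_i)$ are then multiplicatively independent.

Blow up the nine points $p(t_i)$ in $\mathbb P^2_K$. Let $C$ be the strict transform of the cubic, and $U$ its complement. Then $C^2=0$. Up to inversion, the normal bundle $\mathcal N$ of $C$ corresponds to $\lambda_1\cdots\lambda_9\in\mathbb G_m\simeq\Pic^0(C)$, which is not a root of unity.

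A complete curve in $U_\iota(\C)$, of class $nH-\sum m_iE_i$, would restrict trivially to $C$. This would give $3n=\sum m_i$ and $\prod\lambda_i^{m_i}=1$, so the class would be zero. Hence there is no such curve. After blowing up the node, the total transform $D$ of $C$ is of fibre type, and pull-back identifies $\Pic^0(C)$ with $\Pic^0(D_{\mathrm{red}})$.

If $\iota(a)>0$, then $\lambda_1\cdots\lambda_9$ is real and different from $\pm1$. So $\mathcal N$ is not flat, $\tau(D)=0$, and $U_\iota(\C)$ is Stein by Proposition \ref{dichotomy}(i).

If $\iota(a)<0$, then every $\lambda_i$ has modulus one. So $\mathcal N$ is flat, with a character of infinite order. The curve $C$ has arithmetic genus one, so $H^1(C,\mathcal N^{-j})=0$ for all $j\geqslant1$. Therefore $\Pic(kC)\to\Pic(C)$ is injective, and $\cO(C)|_{kC}$ is flat for every $k$. Thus $\tau(D)=\infty$, and Proposition \ref{dichotomy}(ii) applies.
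\end{proof}

For $K=\mathbb Q(\sqrt2)$ and $a=\sqrt2$, one may take $t=2,3,\dots,10$. Indeed, the norms $t^4-2$ are divisible, respectively, by the primes
$$
7,\ 79,\ 127,\ 89,\ 647,\ 2399,\ 23,\ 937,\ 4999,
$$
and none of these primes divides an earlier norm. So we have:

\begin{corollary}
Blow up $\mathbb P^2_\C$ at the points $(t^2-a,\,t^3-at)$, $t=2,\dots,10$, and remove the strict transform of the cubic $y^2=x^2(x+a)$. The resulting surface is Stein for $a=\sqrt2$, and has no non-constant holomorphic function for $a=-\sqrt2$.
\end{corollary}

\end{document}
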